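# Abelian varieties over $\mathbb Q$ with no power isogenous to a Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge4$ there is a geometrically simple $g$-dimensional Prym variety over $\mathbb Q$ no power of which is geometrically isogenous to a Jacobian. This answers a question of de Gaay Fortman and Schreieder. It follows from a uniform finiteness theorem for the curves, of any genus, whose Jacobian is isogenous to a power of a given abelian variety. We also write down a cubic threefold over $\mathbb Q$ whose intermediate Jacobian is isogenous to no Jacobian.

## 1. Introduction

Isogenies, endomorphisms and simplicity are always taken over an algebraic closure. Curves are smooth, projective and connected unless stated otherwise.

### Known results

Zarhin [Za] used Galois theory to construct explicit Prym varieties that are not *isomorphic* to Jacobians. In dimension five they are intermediate Jacobians of cubic threefolds. Katz and Oort asked the harder question of whether some abelian variety over $\overline{\mathbb Q}$ is not *isogenous* to a Jacobian.

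- Chai–Oort [CO], conditionally, and Tsimerman [Ts] proved that CM examples exist for $g\ge4$. Masser–Zannier [MZ] obtained Hodge generic examples over fields of degree bounded in terms of $g$. These are existence results, and I know of no example given by equations.
- De Gaay Fortman and Schreieder [GS] proved that no *power* of a very general complex principally polarized abelian variety of dimension $\ge4$ is isogenous to a Jacobian. They asked for examples over $\overline{\mathbb Q}$ [GS, Remark 1.6].
- De Gaay Fortman and Shankar [GSh] found examples over $\overline{\mathbb Q(t)}$ when $g\ge16$ is a power of $2$. For Hodge generic examples over that field they treat bounded powers.

### New results

Densities are taken with respect to height on $\mathbb P^n(\mathbb Q)$.

**Theorem A.** *Let $g\ge4$.*

1. *There is a $g$-dimensional abelian variety $A/\mathbb Q$ with $\operatorname{End}A=\mathbb Z$ such that no power of $A$ is isogenous to a product of Jacobians. Such $A$ have density one in a rational family of Prym varieties.*
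2. *The same holds for the intermediate Jacobians of a density-one set of cubic threefolds over $\mathbb Q$.*
3. *For a density-one set of monic $f\in\mathbb Q[x]$ of degree $2g+2$, the curve $X:y^2=f(x)$ is the only curve over $\overline{\mathbb Q}$ whose Jacobian is isogenous to a positive power of $JX$.*

Let $T=T(A)=\prod_\ell T_\ell$ be the Tate module and $\psi$ its Weil pairing. We fix an identification $\widehat{\mathbb Z}(1)\cong\widehat{\mathbb Z}$. A principally polarized $A$ over a number field has *level $N$* if its Galois image contains
$$\Gamma(N)=\ker\big(\mathrm{Sp}(T)\to\mathrm{Sp}(T/NT)\big).$$
A place of $\overline{\mathbb Q}$ is *nodal* for $A$ if the semistable reduction of $A$ has toric rank one and simple abelian part.

**Theorem B.** *For $g\ge4$ and $N\ge1$ there is $b=b(g,N)$ with the following property. Let $(A,\lambda)$ be a principally polarized abelian variety over a number field, of dimension $g$ and level $N$, with nodal places above two different primes. Suppose that $JC$ is isogenous to $A^k$. Then $k\le b$, and some isogeny $A^k\to JC$ pulls the canonical polarization back to $\lambda\otimes M$, where $M$ is an integer matrix with entries of absolute value at most $b$.*

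The kernel of that isogeny is killed by $\det M$. By Torelli's theorem, the number of such curves, over all genera together, is therefore bounded in terms of $g$ and $N$. By Fact 2.1 below, a level exists as soon as $\operatorname{End}A=\mathbb Z$. For $k=1$, finiteness follows from Pink's theorem on Galois generic points [Pi]. Theorem B controls all $k$ at once.

For the explicit example put
$$
\begin{aligned}
F_5&=x_1^2x_2+x_2^2x_3+5x_3^2x_1+x_4^3+x_5^3,\\
F_{17}&=x_1^2x_2+x_2^2x_3+x_3^2x_4+17x_4^2x_1+x_5^3,\\
F_p&=x_1^2x_2+x_2^2x_3+x_3^2x_4+x_4^2x_5+px_5^2x_1&&(p=13,19),\\
F_p&=px_1^3+x_1(x_2x_3-x_4x_5)+x_2^3+x_3^3+x_4^3-x_5^3&&(p=11,23),\\
F_7&=7x_1^3-3x_1(x_2x_3-x_4x_5)+x_2^3+2x_3^3-x_4^3-2x_5^3.
\end{aligned}
$$

**Theorem C.** *The cubic threefold $\sum_pF_p/p^2=0$, summed over these seven primes, is smooth. Its intermediate Jacobian is a simple abelian fivefold over $\mathbb Q$ that is isogenous to no Jacobian.*

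Theorem C makes no claim about higher powers, and the exceptional sets in Theorem A are not made explicit.

Both proofs use the fact that all Galois conjugates of a Jacobian are Jacobians, and compare their degenerations at one fixed place. The use of extension classes and of the surface $C-C$ goes back to Bardelli–Pirola [BP]. The obstruction coming from the Segre cubic is due to Gwena [Gw]. Forcing a large Galois image by local conditions follows Hall [Ha] and Anni–Dokchitser [AD].

## 2. Preliminaries

Call a polarized abelian variety over a finitely generated field of characteristic zero *big* if its Galois image contains an open subgroup of $\mathrm{Sp}(T,\psi)$. Bigness is invariant under isogeny and finitely generated field extension, and it implies $\operatorname{End}A=\mathbb Z$.

**Fact 2.1.** *If $\operatorname{End}A=\mathbb Z$ and $A$ has semistable reduction of toric rank one at a discrete valuation, then $A$ is big.*

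Indeed, by [Ha, AGP] the image contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, and hence $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$, for large $\ell$. Hilbert irreducibility gives a specialization over a number field with the same image at one such $\ell$. Cadoret's theorem [Ca], applied to the universal family, says that openness at one $\ell$ implies adelic openness.

### Degenerations

Fix a place of $\overline{\mathbb Q}$ above $p$. Semistable reduction attaches functorially to an abelian variety $P/\overline{\mathbb Q}$ an extension
$$0\to S_P\to G_P\to B_P\to0$$
over $\overline{\mathbb F}_p$ of an abelian variety by a torus. Let $X_P$ and $Y_P$ be the character and cocharacter lattices of $S_P$. We use the following standard facts [SGA7, IX; FC, Chapters II–III].

**(D1)** $Y_P\otimes\widehat{\mathbb Z}$ is an isotropic direct summand of $T(P)$. For $\ell\ne p$ its $\ell$-part is $T_\ell S_P$, with orthogonal complement $T_\ell G_P$.

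**(D2)** A principal polarization on $P$ induces one on $B_P$, compatibly with Weil pairings. It also gives a positive definite monodromy form on $X_P$, and the dual form on $Y_P$. If $w:P\to P'$ has Rosati adjoint $w^\dagger$, then $w$ and $w^\dagger$ induce adjoint maps on cocharacters.

**(D3)** Let $P=JC$. Let $\Gamma$ be the dual graph of the stable reduction, with edge lengths $t_\epsilon$, and let $C_i$ be the normalized components. Then $B_P=\prod JC_i$ with the product polarization. Moreover $X_P=H_1(\Gamma,\mathbb Z)$ with the form $\sum t_\epsilon y_\epsilon^2$, where the $y_\epsilon$ are the edge coordinates. The extension class $X_P\to B_P^\vee=B_P$ sends a simple cycle into $\prod(C_i-C_i)$: the $i$-th coordinate is the difference of the points where the cycle enters and leaves $C_i$, or zero.

A lattice $X=H_1(\Gamma,\mathbb Z)$ with such a form is called *cographic*. We may contract bridges, and merge the two edges of a two-edge cut by adding their lengths, without changing $X$. Thus $\Gamma$ can be taken $3$-edge-connected.

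**Lemma 2.2.** *Let $X$ be cographic.*

*(a) The shortest vectors in a class of $X/2X$ are those with coordinates in $\{0,\pm1\}$. A vector $\chi\ne0$ is a simple cycle if and only if $\pm\chi$ are the only shortest vectors in its class. In particular, isometries between cographic lattices preserve simple cycles.*

*(b) If the bilinear form on $X$ takes values in $\frac1m\mathbb Z$, then $X^\vee$ is generated by vectors of squared length at most $m$.*

*Proof.* (a) A class modulo $2$ is a subgraph with even degrees, and its shortest representatives are its Eulerian orientations. Such an orientation decomposes into directed simple cycles, each of which can be reversed. So there are exactly two orientations precisely when the subgraph is one simple cycle.

(b) Take $\Gamma$ to be $3$-edge-connected. By Menger's theorem each edge $\epsilon$ is the only common edge of two simple cycles (take a loop twice). Their product is $\pm t_\epsilon$, so $t_\epsilon\ge1/m$. The functionals $y_\epsilon$ generate $X^\vee$, and $y_\epsilon(\chi)^2\le m\|\chi\|^2$ for all $\chi$. ∎

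## 3. Torsion cosets in $C-C$

**Proposition 3.1.** *There is an absolute integer $c\ge1$ with the following property. Let $C$ be a curve over an algebraically closed field $\kappa$ such that $JC$ has no abelian subvariety of dimension $1$ or $2$. If $h\in JC$ is torsion and $z+\mathbb Zh\subset C-C$ for some $z$, then $ch=0$.*

*Proof.* First suppose that the genus is at most $55$. These curves occur in a family over a scheme of finite type over $\mathbb Z$. Let $\mathcal J$ be its relative Jacobian and $\mathcal S\subset\mathcal J$ the closed image of the difference map. The set
$$Z=\{(z,h):z+jh\in\mathcal S\text{ for all }j\in\mathbb Z\}$$
is closed in the fibre square of $\mathcal J$. The first projection $Z\to\mathcal J$ is of finite type, so its finite geometric fibres have bounded cardinality.

The fibre over our point $z$ is finite. Otherwise it contains a non-torsion point $h'$ over an extension of $\kappa$. The closure of $z+\mathbb Zh'$ then contains a translate of a nonzero abelian subvariety and lies in $C-C$, which is excluded. Since this fibre contains $\mathbb Zh$, an absolute integer $c_0$ kills $h$.

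Now let the genus be arbitrary. Choose a periodic sequence of divisors $D_j=P_j-Q_j$ representing $z+jh$. Then
$$D_{j+1}-2D_j+D_{j-1}=\operatorname{div}f_j,\qquad \deg f_j\le4.$$
If all $f_j$ are constant, the $D_j$ form a periodic arithmetic progression in a torsion-free group, so $h=0$.

Otherwise the $f_j$ generate the function field of a curve $C'$, with a map $\pi:C\to C'$ of degree $d\le4$. Each new generator at least halves this degree, so three of the $f_j$ suffice. Thus $C'$ is birational to a curve of Segre degree at most $12$ in $(\mathbb P^1)^3$, and its genus is at most $55$. Its Jacobian is an isogeny factor of $JC$, and $\pi_*z+\mathbb Z\pi_*h\subset C'-C'$. Hence $c_0\pi_*h=0$.

In $\operatorname{Div}C/\pi^*\operatorname{Div}C'$ the $D_j$ form a periodic arithmetic progression, so $D_1-D_0$ is torsion there. The torsion of this group is killed by $d$, because the gcd of the multiplicities in each fibre divides $d$. Thus $dh=\pi^*h''$ for some $h''\in JC'$. Therefore $d^2h=d\,\pi^*\pi_*h$, and $c=144c_0$ works. ∎

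## 4. Proof of Theorem B

Put $J=JC$, $W_1=\operatorname{Hom}(A,J)$ and $W=W_1\otimes\mathbb Q$. Since $\operatorname{End}A=\mathbb Z$, the space $W$ has dimension $k$. It carries the positive definite form $\beta(w,w')=w^\dagger w'\in\mathbb Q$. We regard $\Lambda=T(J)$ as a lattice in $T\otimes W$, self-dual for $\psi\otimes\beta$.

Let $\sigma$ be a Galois automorphism acting on $T$ by $u\in\mathrm{Sp}(T)$. Write $J=A^k/F$, so that $\sigma J=A^k/\sigma F$. This gives a quasi-isogeny $J\to\sigma J$ which respects the polarizations and identifies $T(\sigma J)$ with $u\Lambda$. Of course $\sigma J=J(\sigma C)$.

For $x\in T_\ell$ write $\theta_x(y)=\psi(y,x)x$. Endomorphisms of $T_\ell$ act on $T_\ell\otimes W$ through the first factor.

### Step 1. Moving the extension class

Fix a prime $\ell$ and a nodal place above a prime $p\ne\ell$. Let $e$ generate $T_\ell S_A$. By (D1),
$$\Lambda^1:=\Lambda_\ell\cap(e^\perp\otimes W)=T_\ell G_J,\qquad
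\Lambda^2:=\Lambda_\ell\cap(\mathbb Z_\ell e\otimes W)=T_\ell S_J .$$
For $a\in e^\perp\subset T_\ell$ put
$$n_a(x)=\psi(x,e)a+\psi(x,a)e.$$
This operator is skew-adjoint, has square zero, kills $e$, and has image in $e^\perp$. We claim that
$$cN\,n_a\Lambda^1\subset\Lambda^2.\tag{1}$$

Choose $\sigma$ acting as $u=1+Nn_a$ on $T_\ell$ and trivially at all other primes. The quasi-isogenies $J\to\sigma^jJ$ and their inverses have only powers of $\ell$ in their denominators. Since $u$ is trivial on the graded pieces of $\mathbb Z_\ell e\subset e^\perp\subset T_\ell$, they induce isomorphisms on the tori and on the abelian parts. These isomorphisms respect monodromy forms and polarizations.

We may therefore view every $G_{\sigma^jJ}$ as an extension of $B=B_J$ by $S=S_J$. Let $\eta_j\in\operatorname{Ext}(B,S)=\operatorname{Hom}(X_J,B)$ be its class.

The operator $Nn_a$ induces $\nu:T_\ell B\to T_\ell S\otimes\mathbb Q$. Its reduction modulo $T_\ell S$ is a homomorphism $\bar\nu:B[\ell^r]\to S$ for large $r$. Let $E$ be the quotient of $S\times B$ by the graph of $\bar\nu$, mapped to $B$ by $\ell^r\mathrm{pr}_2$. The map $\bar\nu\mapsto[E]\in\operatorname{Ext}(B,S)$ is additive, and it is injective because $\operatorname{Hom}(B,S)=0$. We have
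$$T_\ell E=\{(s+\nu(x),x):s\in T_\ell S,\ x\in T_\ell B\}.$$
So the Baer sum $G_J+jE$ is related to $G_J$ by an $\ell$-power quasi-isogeny which is the identity on $S$ and $B$, and its Tate module is $(1+jNn_a)\Lambda^1=u^j\Lambda^1$. The same description applies to $G_{\sigma^jJ}$. Hence
$$\eta_j=\eta_0+j[E].$$

Let $\chi\in X_J$ be a simple cycle. By Lemma 2.2(a) it is a simple cycle for every $\sigma^jC$. The subset $\prod(C_i-C_i)$ of $B$ depends only on the polarized variety $B$, by uniqueness of the decomposition into indecomposable factors and Torelli's theorem. So (D3) gives
$$\eta_0(\chi)+j[E](\chi)\in\prod(C_i-C_i)\qquad\text{for all }j\in\mathbb Z.$$
Every $JC_i$ is isogenous to a power of $B_A$, which is simple of dimension $g-1\ge3$. Proposition 3.1 gives $c[E](\chi)=0$. Simple cycles generate $X_J$, so $c[E]=0$ and $c\bar\nu=0$. This is (1).

### Step 2. Bounding the lattice

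Let $x\in\Lambda_\ell$. By (1) and skew-adjointness, $cNn_ax$ pairs integrally with $\Lambda^1$. Since $\Lambda^1/\Lambda^2$ is self-dual,
$$cNn_ax\in\Lambda^1+\mathbb Z_\ell e\otimes W.$$
Choose $a,a'\in e^\perp$ with $\psi(a,a')=1$, so that $n_{a'}n_a=\theta_e$. Applying (1) to $a'$ shows that $D\theta_e$ preserves $\Lambda_\ell$, where $D=(cN)^2$.

The same holds for all Galois conjugates of $C$. The $\ell$-part of $\Gamma(N)$ is transitive on the primitive vectors congruent to $e$ modulo $N$, and every vector of $e+NT_\ell$ is a multiple of such a vector. Hence $D\theta_{e'}$ preserves $\Lambda_\ell$ for all $e'\in e+NT_\ell$. From
$$\theta_{e+Nx}+\theta_{e-Nx}-2\theta_e=2N^2\theta_x$$
we see that $2N^2D\theta_x$ preserves $\Lambda_\ell$ for every $x\in T_\ell$.

If $\psi(x,y)=1$, then $\theta_y\theta_x$ is the map $z\mapsto\psi(z,x)y$. These maps span $\operatorname{End}(T_\ell)$. Thus, with $m=(2N^2D)^2$, all of $m\operatorname{End}(T_\ell)$ preserves $\Lambda_\ell$. This holds for every $\ell$.

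We have $W_1=\{w\in W:T\otimes w\subset\Lambda\}$. Applying matrix units to an element of $\Lambda$ gives
$$T\otimes W_1\subset\Lambda\subset m^{-1}T\otimes W_1.\tag{2}$$
Dualizing the second inclusion gives $mT\otimes W_1^\vee\subset\Lambda$, that is,
$$mW_1^\vee\subset W_1.\tag{3}$$

### Step 3. Finding short homomorphisms

At a nodal place identify $Y_A$ with $\mathbb Z$. Then $Y_J$ is a lattice in $W$, and by (D2) its form is a positive multiple of $\beta$. Rescale the edge lengths so that it equals $\beta$.

By (2), $m$ kills the kernel of $A\otimes W_1\to J$, so $W_1\subset Y_J\subset m^{-1}W_1$. Therefore $X_J=Y_J^\vee\subset W_1^\vee$, and by (3) its form takes values in $\frac1m\mathbb Z$. By Lemma 2.2(b), $Y_J$ is generated by vectors of squared length at most $m$. Multiplying by $m$, we obtain independent elements
$$w_1,\dots,w_k\in W_1,\qquad\beta(w_i,w_i)\le m^3.$$
They define an isogeny $A^k\to J$ with $M=(\beta(w_i,w_j))$. It remains to bound $k$.

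### Step 4. Bounding the genus

Let $\alpha_i:C\to A$ be the composite of an Abel–Jacobi map with $w_i^\dagger$, and let $\Theta$ be a theta divisor of $A$. Then $\deg\alpha_i^*\Theta=g\,\beta(w_i,w_i)$. So $\alpha_i$ is nonconstant, of degree at most $d=3gm^3$ for the very ample divisor $3\Theta$.

Let $C'$ be the normalization of the image of $(\alpha_1,\dots,\alpha_k)$. The function field of $\alpha_1(C)$ has index at most $d$ in that of $C$, and each enlargement at least halves the index. Hence $r\le1+\log_2d$ of the $\alpha_i$ already map $C'$ birationally into $A^r$. The image has degree at most $rd$, so $C'$ has genus at most $(rd)^2$.

The isogeny $(w_i^\dagger):J\to A^k$ factors through $JC'$. Thus $gk\le(rd)^2$. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *Let $\mathcal A$ be a polarized abelian scheme of relative dimension $g\ge4$ over a dense open $U\subset\mathbb P^n_{\mathbb Q}$, with big generic fibre. Suppose that along some prime divisor $\Delta\subset\mathbb P^n_{\mathbb Q}$ it has semistable reduction of toric rank one with big abelian part. Then for a density-one set of $u\in U(\mathbb Q)$, the fibre $\mathcal A_u$ is big and the following hold.*

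*(a) If no power of the geometric generic fibre is isogenous to a Jacobian, the same is true of $\mathcal A_u$.*

*(b) Suppose $\mathcal A=J\mathcal X$ for a family of curves $\mathcal X$. If the geometric generic curve is the only curve whose Jacobian is isogenous to a power of its Jacobian, the same is true of $\mathcal X_u$.*

*Proof.* **The level.** Zywina [Zy, Theorem 1.1] proves that, for a density-one set of $u$, the Galois image of $\mathcal A_u$ has bounded index in the generic Galois image. Over a connected finite étale cover $U'\to U$, the scheme $\mathcal A$ is isogenous to a principally polarized $(\mathcal A',\lambda)$. The group $\mathrm{Sp}_{2g}(\widehat{\mathbb Z})$ has only finitely many open subgroups of each index. So there is one $N$ such that all fibres of $\mathcal A'$ above these $u$ have level $N$.

**Nodal places.** Spread the semiabelian model along $\Delta$ over an open subscheme of $\mathbb P^n_{\mathbb Z}$. After shrinking, the closure $\mathcal D$ of $\Delta$ in it is normal of dimension $n$. Over $\mathcal D$ the model is an extension of an abelian scheme $\mathcal B$ by a rank-one torus.

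Let $t$ kill all roots of unity of degree at most $(2g)^2$. Let $x\in\mathcal D$ be a closed point, with Frobenius $\pi$ on $\mathcal B_x$. Suppose $\pi^t$ has irreducible characteristic polynomial. Then the eigenvalues of $\pi$ are conjugate, and no ratio of two of them is a root of unity. So every power of $\pi$ has irreducible characteristic polynomial, and $\mathcal B_x$ is simple.

For large $\ell$ the monodromy group of $\mathcal B[\ell]$ contains $\mathrm{Sp}_{2g-2}(\mathbb F_\ell)$. This group has an irreducible cyclic subgroup of order $\ell^{g-1}+1$, and for large $\ell$ the $t$-th power of a generator is still irreducible. By Chebotarev's theorem for schemes [Se], the closed points $x$ with $\mathcal B_x$ simple contain a set of positive Dirichlet density. Thus $\sum|\kappa(x)|^{-n}$ diverges over these points. Points whose residue field is not a prime field contribute a finite amount, because $|\mathcal D(\mathbb F_q)|=O(q^{n-1})$.

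Let $\delta_p$ be the proportion of $\mathbb P^n(\mathbb F_p)$ formed by the points $x\in\mathcal D(\mathbb F_p)$ with $\mathcal B_x$ simple. We have shown that $\sum\delta_p=\infty$. If $u$ reduces to such a point, the places above $p$ are nodal for $\mathcal A_u$. Reductions of rational points at finitely many primes are jointly equidistributed. Hence a density-one set of $u$ has at least two such primes.

**Conclusion.** For the remaining $u$, Theorem B says that every Jacobian isogenous to a power of $\mathcal A_u$ is a quotient of a fibre of $(\mathcal A'^k,\lambda\otimes M)$, with $(k,M)$ in a fixed finite list. Enlarge $U'$ to trivialize the kernels of these polarizations. We obtain finitely many principally polarized abelian schemes $\mathcal J/U'$, each isogenous to a power of $\mathcal A$, whose fibres include all these Jacobians.

The locus where $\mathcal J$ is a canonically polarized Jacobian is constructible. If it is not dense, discard its image in $U$, which has density zero. If it is dense, the geometric generic fibre of $\mathcal J$ is a Jacobian. In case (a) this is impossible. In case (b) it forces $\mathcal J$ and $J\mathcal X$ to have the same moduli map, and Torelli's theorem finishes the proof. ∎

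We use the following results [GS, Theorems 1.1 and 1.2] about geometric generic fibres.

- No power of the generic principally polarized abelian fourfold, or of the intermediate Jacobian of the generic cubic threefold, is isogenous to a product of Jacobians.
- If $X$ is the generic hyperelliptic curve of genus $\ge4$ and $JC$ is isogenous to $(JX)^k$, then $k=1$ and $C\cong X$.

If $A$ is simple and a power of $A$ is isogenous to a product of Jacobians, each factor is isogenous to a power of $A$. So it suffices to exclude single Jacobians.

**Parts (2) and (3).** Take for $\Delta$ the discriminant. Generic hyperelliptic Jacobians are big [AC], and along $\Delta$ the abelian part is the generic hyperelliptic Jacobian of genus $g-1$.

Intermediate Jacobians of cubic threefolds form an abelian scheme defined over $\mathbb Q$, with Tate module $H^3(X,\widehat{\mathbb Z}(2))$ [De]. Its generic fibre is big [Be2]. Along $\Delta$ the reduction is semistable of toric rank one, and the abelian part is the Jacobian of the generic curve of genus four [CG], which is big. Proposition 5.1 applies in both cases.

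**Part (1).** For $r\ge1$ let $\mathcal R_r$ be the moduli space of triples $(C,L,D)$, where $C$ has genus three, $\deg L=r$, and $D\in|L^2|$ is reduced. It is irreducible of dimension $6+2r$. Let $P_r$ be the Prym variety of the generic associated double cover; it has dimension $r+2$. The Prym map is dominant for $r=1$ [FNS] and for $r=2$ [NR]. Hence $P_1$ and $P_2$ are big, and $P_2$ is isogenous to the generic principally polarized fourfold.

For $r\ge2$ we parametrize these covers rationally over $\mathbb Q$. Take the plane quartics $C$ through four fixed rational points $q_0,\dots,q_3$ in general position, and put
$$L=\mathcal O_C\big(q_1+q_2+q_3+(r-3)q_0\big).$$
These pairs dominate the universal Picard variety. Over an open set of quartics the spaces $H^0(C,L^2)$ form a trivial vector bundle. Its total space is open in a projective space over $\mathbb Q$. The sections with simple zeros form an open set $U$ dominating $\mathcal R_r$, over which the Prym variety is defined.

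Let $(C,L',D')$ be generic in $\mathcal R_{r-1}$ and let $q\in C$ be generic. Then $L=L'(q)$ is a generic line bundle. For $r=2$ this holds because $L'$ ranges over a surface, which is not stable under translation by all of $C-C$. By a dimension count, the sections with divisor $D'+2q$ are the generic points of a divisor in our parameter space. Let $\Delta$ be a component.

Along $\Delta$ the cover has one non-separating node, and its normalization is the cover given by $(C,L',D')$. Thus $P_r$ has semistable reduction of toric rank one, with abelian part isogenous to $P_{r-1}$.

We show by induction that $P_r$ is big for $r\ge3$. The extension class of the degenerate Jacobian is the difference of the two points above $q$. It is non-torsion because $q$ is generic. So the reduction of $P_r$ does not split up to isogeny. As $P_{r-1}$ is simple, so is $P_r$. The division algebra $\operatorname{End}(P_r)\otimes\mathbb Q$ acts on the one-dimensional rational character space of the torus, and so equals $\mathbb Q$. Fact 2.1 now shows that $P_r$ is big.

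Finally, suppose a power of $P_r$ with $r\ge3$ were isogenous to a product of Jacobians. Taking abelian parts of reductions along $\Delta$ gives the same for $P_{r-1}$, and eventually for $P_2$. This contradicts [GS]. Proposition 5.1(a), with $r=g-2$, completes the proof. ∎

## 6. Proof of Theorem C

### A criterion

**Proposition 6.1.** *Let $A$ be a principally polarized abelian variety over a number field, with $\operatorname{End}A=\mathbb Z$. Suppose that the Galois group acts transitively on the Lagrangian direct summands of $T$. Suppose also that at some place $A$ is totally degenerate and $X_A$ is not cographic. Then $A$ is isogenous to no Jacobian.*

*Proof.* Let $J$ be a Jacobian isogenous to $A$. The lattice $\Lambda=T(J)\subset T\otimes\mathbb Q$ is self-dual for a rational multiple of $\psi$. For each $\ell$ there is a symplectic basis $e_i,f_i$ of $T_\ell$ such that $\Lambda_\ell$ has basis $\ell^{a_i}e_i,\ \ell^{b_i}f_i$, with $a_i\le b_i$ and $a_i+b_i=s$ independent of $i$.

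Put $m_\ell=\lfloor s/2\rfloor$, so that $a_i\le m_\ell\le b_i$. The vectors $e_i+\ell^{b_i-m_\ell}f_i$ span a Lagrangian summand $L_\ell$, and
$$\Lambda_\ell\cap(L_\ell\otimes\mathbb Q)=\ell^{m_\ell}L_\ell.$$
Put $L=\prod L_\ell$ and $n=\prod\ell^{m_\ell}\in\mathbb Q$. Choose $\sigma$ with $\sigma L=Y_A\otimes\widehat{\mathbb Z}$. By (D1), $Y_{\sigma J}=nY_A$. By (D2), $X_A$ is then similar to $X_{\sigma J}$, which is cographic. This is a contradiction. ∎

Let $X$ be the cubic of Theorem C. At each of the seven primes it has an equation congruent to $F_p$ modulo $p^2$. Write $A$ for its intermediate Jacobian and $\Phi_n$ for the $n$-th cyclotomic polynomial.

### Local monodromy

**Lemma 6.2.** *$X$ is smooth. Let $\ell\neq p$.*

*(a) For $p=5,17,13,19$, inertia at $p$ acts on $T_\ell$ through a finite tame cyclic group. A generator $\sigma_p$ has characteristic polynomial $\Phi_9\Phi_3^2$, $\Phi_{15}\Phi_3$, $\Phi_{11}$, $\Phi_{11}$ respectively.*

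*(b) For $p=11,23$, inertia contains a transvection that is nontrivial modulo $\ell$.*

*Proof.* (a) Put $m=3,4,5,5$ respectively. Let $w_i=(-2)^{i-1}/((-2)^m-1)$ for $i\le m$, and $w_i=0$ otherwise. The substitution $x_i\mapsto p^{w_i}x_i$ is defined over a tame extension and turns $F_p$ into
$$K=x_1^2x_2+\dots+x_m^2x_1+\sum_{i>m}x_i^3.$$
Since $w_i\ge-8/15$, the terms divisible by $p^2$ keep positive valuation. The form $K$ is smooth modulo $p$ because $p\nmid6((-2)^m-1)$. So $X$ is smooth, and inertia acts through the automorphism $\operatorname{diag}(e^{2\pi iw_j})$ of $K=0$.

Its eigenvalues can be computed in characteristic zero. On the residue basis $x_j\Omega/K^2$ of $H^{2,1}$ their exponents are $w_j+\sum_iw_i$. For $m=3,4,5$ these are
$$-\tfrac19(4,1,7,3,3),\qquad-\tfrac1{15}(4,7,1,13,5),\qquad-\tfrac1{11}(4,3,5,1,9).$$
Together with the complex conjugates, this proves (a).

(b) In $\mathbb P^3$ consider the curve cut on the quadric $Q:x_2x_3=x_4x_5$ by $x_2^3+x_3^3+x_4^3-x_5^3$. It is the smooth curve $s^3t^3+1+s^3-t^3=0$ of genus four in $\mathbb P^1\times\mathbb P^1$. So the special fibre $X_0$ has exactly one singular point, a node, and the term $px_1^3$ makes the total space regular.

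By Picard–Lefschetz [SGA7, XV], inertia acts by the transvections along a vanishing cycle $\delta$, and $H^3(X_0,\mathbb F_\ell)$ surjects onto $\delta^\perp$ in $H^3(X,\mathbb F_\ell)$. Now $X_0$ is obtained by blowing up the curve in $\mathbb P^3$ and contracting $Q$. The restriction of $H^2$ from the blow-up to $Q$ has image spanned by the class $(1,1)$. Hence $\dim H^3(X_0,\mathbb F_\ell)=8+1<10$, and $\delta\not\equiv0\pmod\ell$. ∎

Let $R$ be the lattice of integer functions on the edges of the complete graph $K_5$ whose sum at every vertex is zero, with the form $\sum f(\epsilon)^2$. It has rank five.

**Lemma 6.3.** *At $7$ the variety $A$ is semistable and totally degenerate, and $X_A$ is similar to $R$. The monodromy form is nondegenerate modulo every prime $\ell\ge5$. Frobenius acts on $X_A$ with order three and characteristic polynomial $\Phi_3^2\Phi_1$.*

*Proof.* Let $\rho_1,\rho_2,\rho_3$ be the cube roots of $2$. They generate the unramified cubic extension of $\mathbb Q_7$. Put
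$$\xi_i=x_1+\rho_ix_2+\rho_i^2x_3,\qquad\eta_i=x_1+\rho_ix_4+\rho_i^2x_5.$$
Then $\sum\xi_i=\sum\eta_i=3x_1$ and
$$2F_7=\xi_1\xi_2\xi_3-\eta_1\eta_2\eta_3+14x_1^3.$$
So the special fibre $X_0$ is a Segre cubic. Its singular points are the nine points where $\xi$ and $\eta$ are standard basis vectors, and the point $\xi=\eta=(1,1,1)$. All have $x_1\ne0$, so the total space is regular.

Let $\omega=2\in\mathbb F_7$, a primitive cube root of unity. The line $l:\xi=\omega\eta,\ x_1=0$ is defined over $\mathbb F_7$ and lies in the smooth locus of $X_0$. Such a line on a cubic threefold is unobstructed, so it lifts to $\mathbb Z_7$. Projection from the lift gives a conic bundle over $\mathbb P^2_{\mathbb Z_7}$ with regular total space and a quintic discriminant $\mathcal D$. The discriminant does not vanish identically modulo $7$, since $X_0$ has isolated singularities.

With indices modulo $3$, the cubic $X_0$ contains the planes
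$$\Pi_i:\ \xi_i=\eta_i=0\ \ (i=1,2,3),\qquad\Pi_4:\ \xi_j=\eta_{j+1}\ \forall j,\qquad\Pi_5:\ \xi_j=\eta_{j-1}\ \forall j.$$
Each meets $l$ in one point, and any two meet in one point. In the coordinates $z_i=\xi_i-\omega\eta_i$ they project to the lines with equations
$$z_1,\quad z_2,\quad z_3,\quad z_1+\omega^2z_2+\omega z_3,\quad z_1+\omega z_2+\omega^2z_3,$$
no three of which are concurrent. Over the $i$-th line every conic contains a line of $\Pi_i$. So these five lines form the special fibre of $\mathcal D$.

A conic has rank at most one only over a singular point of the discriminant, and rank zero only over a point of multiplicity at least three. Over the node $ij$ the conic consists of two distinct lines, one in $\Pi_i$ and one in $\Pi_j$. Thus all singular conics have rank two, and their components form an étale double cover $\widetilde{\mathcal D}\to\mathcal D$. Locally the conic bundle is $uv=\phi$, where $\phi$ defines $\mathcal D$. Hence $\mathcal D$ is regular and all edge lengths are $1$. The variety $A_{\mathbb Q_7}$ is the Prym variety of the generic fibre of this cover [Be1].

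Over the $i$-th line the cover has two sheets: $i^+$, formed by the lines in $\Pi_i$, and $i^-$. At the node $ij$, the sheet $i^+$ meets $j^-$. So the dual graph $\widetilde\Gamma$ is the bipartite double cover of $K_5$. Its cycles are the integer matrices $(z_{ij})$ with zero diagonal and zero row and column sums. The involution $\iota$ acts by $z\mapsto-z^{\mathsf t}$.

It follows that $(1-\iota)H_1(\widetilde\Gamma,\mathbb Z)\subset R$. Equality holds, because each element of $R$ is a sum of closed walks with alternating signs, and these lift to $\widetilde\Gamma$. Now $Y_A$ is the anti-invariant part of $H^1(\widetilde\Gamma,\mathbb Z)$. Its dual is $X_A=\frac12(1-\iota)H_1(\widetilde\Gamma,\mathbb Z)$. Thus $X_A$ is $R$, with the form scaled by a power of $2$.

The lattice $R$ is the orthogonal complement in $\mathbb Z^{10}$ of five vertex vectors whose Gram determinant is $8\cdot3^4$. This gives the nondegeneracy. Finally, Frobenius permutes $\Pi_1,\Pi_2,\Pi_3$ cyclically and fixes $\Pi_4,\Pi_5$. It fixes one edge and two vertices of $K_5$, so its trace on $R$ is $1-2=-1$. This gives the characteristic polynomial. ∎

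**Lemma 6.4.** *$R$ is not cographic.*

*Proof.* A class in $R/2R$ is a subgraph of $K_5$ with even degrees and an even number of edges. Apart from isolated vertices it is connected. Alternating signs along an Euler circuit give a representative with coordinates in $\{0,\pm1\}$.

Therefore, both for $R$ (with $t_\epsilon=1$) and for a cographic lattice, the minimal squared length in a class $\xi$ modulo $2$ is
$$\tfrac12\sum_\epsilon t_\epsilon\big(1-(-1)^{y_\epsilon(\xi)}\big).$$
By independence of characters, this function determines the set of nonzero edge functionals modulo $2$. For $R$ there are ten distinct ones. On each nonzero class an even number of them, at least four, are nonzero.

A $3$-edge-connected graph has distinct nonzero edge functionals. If it represented $R$, it would have ten edges and six vertices, and all its cycles would have even length at least four. But a simple bipartite graph on six vertices has at most nine edges. ∎

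### The Galois image

Let $G$ be the Galois image on $T$. Fix $\ell$ and put $V=T/\ell T$.

**Irreducibility.** Suppose $\ell\ne11$, and choose $p\in\{13,19\}$ different from $\ell$. Frobenius conjugates $\sigma_p$ to $\sigma_p^p$, so the eigenvalues of $\sigma_p$ on a stable subspace are closed under $p$-th powers. Since $p$ is a primitive root modulo $11$, the module $V$ is irreducible.

Let $\ell=11$. Then $T_{11}$ is free of rank one over $\mathbb Z_{11}[\sigma_{13}]\cong\mathbb Z_{11}[\zeta_{11}]$. So $\sigma_{13}$ is a single Jordan block on $V$, and the stable subspaces form a chain. If $V$ is reducible, the minimal nonzero stable subspace $U$ satisfies $U\subset U^\perp$.

Both $\Phi_9$ and $\Phi_3$ are irreducible modulo $11$, and $\sigma_5$ has the same characteristic polynomial on $U$ and on $V/U^\perp$. Hence $\dim U=2$. The element $\sigma_{17}^3$ has characteristic polynomial $\Phi_5^2\Phi_1^2$. Since $17$ is a primitive root modulo $5$, this element acts trivially on the two-dimensional modules $U$ and $V/U^\perp$. That gives the eigenvalue $1$ multiplicity at least four, a contradiction.

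**The group generated by transvections.** By Lemma 6.2(b), $G$ contains a transvection of $V$. Let $\Sigma$ be the $G$-orbit of its direction, and let $H\subset\mathrm{Sp}(V)$ be generated by its conjugates. Join two elements of $\Sigma$ if they are not orthogonal. The connected components span mutually orthogonal subspaces, permuted transitively by $G$. By irreducibility $V$ is their direct sum. So either there is one component, or there are five nondegenerate planes $V_i$.

Suppose there are five planes. An element of order $11$ preserves each of them. For $\ell=11$ this contradicts the single Jordan block. Otherwise it forces $\ell\equiv\pm1\pmod{11}$, so $\ell\ge23$.

A generator $\tau$ of inertia at $7$ then has order $\ell$ on $V$, and also preserves each plane. Up to a unit, $\psi(x,(\tau-1)y)$ is the monodromy form on the quotient $X_A/\ell X_A$ of $V$. This form is nondegenerate by Lemma 6.3. Hence $\tau-1$ has rank one on each plane, and the planes map to five orthogonal non-isotropic lines spanning $X_A/\ell X_A$.

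Frobenius permutes these lines by an isometry of order three. It fixes at least two lines, and acts on each of them by a scalar $s$ with $s^2=s^3=1$. This contradicts the characteristic polynomial $\Phi_3^2\Phi_1$.

So $\Sigma$ is connected. A nonzero $H$-stable subspace is not orthogonal to all of $\Sigma$. It therefore contains one element of $\Sigma$, and hence all of them. Thus $H$ is irreducible.

McLaughlin [Mc] classified the irreducible groups generated by transvections over prime fields. For odd $\ell$ we get $H=\mathrm{Sp}_{10}(\mathbb F_\ell)$. For $\ell=2$ the possibilities are $\mathrm{Sp}_{10}$, $\mathrm O^\pm_{10}$, and $S_{11}\subset S_{12}$ acting on the ten-dimensional heart of the permutation module.

The element $\sigma_{17}^5$ has order three and no fixed vector. It normalizes $H$, and each of these groups is its own normalizer in $\mathrm{Sp}_{10}(\mathbb F_2)$, so it lies in $H$. This excludes the symmetric groups, since a permutation of order three of twelve letters has at least four orbits. Likewise $\sigma_{13}\in H$ excludes $\mathrm O^+_{10}(\mathbb F_2)$, whose order is prime to $11$. Hence $H\supset\mathrm O^-_{10}(\mathbb F_2)$.

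**Lifting.** For every $\ell$, the set $\Sigma$ contains a basis of $V$ and all its pairwise sums. This is clear for odd $\ell$. For $\ell=2$, $\Sigma$ contains all nonsingular vectors. Model $V$ as the even-weight vectors in $\mathbb F_2^{11}$, with half the weight as quadratic form, and take the basis $e_i+e_{11}$.

The corresponding operators $\theta_\delta$ span $\mathfrak{sp}_{10}(\mathbb F_\ell)$. So the $\ell^n$-th powers of our $\ell$-adic transvections generate each successive congruence quotient. The image $G_\ell$ therefore contains the kernel of $\mathrm{Sp}(T_\ell)\to\mathrm{Sp}(V)$. In particular $G_\ell\supset\mathrm{Sp}(T_\ell)$ for odd $\ell$, and $\operatorname{End}A=\mathbb Z$.

A quadratic form of minus type restricts to a nonzero linear form on every Lagrangian of $\mathbb F_2^{10}$. By Witt's theorem, $\mathrm O^-_{10}(\mathbb F_2)$ is transitive on these Lagrangians. The congruence kernel is transitive on the lifts of each one. Thus $G_2$ is transitive on the Lagrangian summands of $T_2$.

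Finally, the closed commutator subgroup of $G$ surjects onto $\mathrm{Sp}_{10}(\mathbb Z_\ell)$ for each odd $\ell$. The only finite simple quotient of that group is $\mathrm{PSp}_{10}(\mathbb F_\ell)$, which is not a composition factor of the image at any other prime. By Goursat's lemma,
$$G\supset\{1\}\times\prod_{\ell\text{ odd}}\mathrm{Sp}(T_\ell).$$
So $G$ is transitive on the Lagrangian summands of $T$. Proposition 6.1 and Lemmas 6.3 and 6.4 prove Theorem C. ∎
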